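\documentclass[a4paper,12pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{Remark}{Remark}
\newtheorem*{Example}{Example}

\title{Simple panel-regular lattices in buildings of type $\tilde A_2$, and virtually simple ones in type $\tilde C_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Essert's panel-regular lattices include simple groups acting on buildings of type $\tilde A_2$ and order $p^e$, for every prime $p$ and every $e\ge 15$. These groups are not sofic. As far as we know, they are the first lattices in buildings of type $\tilde A_2$ shown not to be residually finite. Moreover, every non-trivial change of at most $p^{e-21}$ rows in the difference matrix of the standard arithmetic lattice gives a virtually simple lattice. We also obtain an infinite family of virtually simple panel-regular lattices in type $\tilde C_2$. No computer calculation is used.
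\end{abstract}

\addtocounter{section}{-1}
\section{Introduction}

Essert \cite{Ess} used Singer groups of generalised polygons to construct uniform lattices in buildings of types $\tilde A_2$ and $\tilde C_2$. They act regularly on panels and have short presentations. Most of the buildings are \emph{exotic}, that is, they do not come from algebraic groups.

Bader, Caprace and L\'ecureux conjectured that every uniform lattice in an exotic building of type $\tilde A_2$ is virtually simple \cite[Conjecture~1.5]{BCL}. The conjecture is extended to the other types in \cite[Conjecture~B]{LW}. By the normal subgroup theorems of \cite{BFL,LW}, what has to be shown is that the lattices are not residually finite. To our knowledge, this was not known for any lattice of type $\tilde A_2$. We prove it for infinite families of Essert's lattices of both types.

\paragraph{Details} Given a finite quotient of a lattice, we write down a bilinear form over a field of characteristic $p$ as a sum over chambers, and we estimate its rank twice. Grouping the chambers by their vertices of the third type shows that the rank is small, because the incidence matrix of the projective plane of order $p^e$ has small $p$-rank. Grouping them by the opposite panels produces sums of polynomials over lines. These would vanish for the standard lattice. For a slightly modified lattice they leave a small remainder at every panel, and the remainders add up to a form of large rank.

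\paragraph{Previous results} Witzel \cite{Wit} classified the panel-regular lattices of type $\tilde A_2$ with cyclic vertex stabilisers up to isomorphism, and Radu \cite{Rad} proved that almost all of them act on exotic buildings. Such lattices are not linear \cite{BCL}. The only lattices in irreducible affine buildings previously known not to be residually finite are, up to commensurability, five examples of type $\tilde C_2$ and thickness $3$ or $4$, due to Titz Mite and Witzel \cite{TW}. They were found by a computer search and inherit the property from lattices in products of trees. Buildings of type $\tilde A_2$ contain no product of two branching trees.

The idea of playing polynomial sums over lines against a factorisation of small rank at the third vertex of a triangle comes from OpenAI's hyperbolic group which is not residually finite \cite{OAI}. Sandhu and Thom \cite{ST} built on that construction to obtain a non-sofic hyperbolic group. The complex in \cite{OAI} has complete bipartite links at one vertex and links of large girth at the other two, and neither occurs in type $\tilde A_2$. Here the $p$-rank of the plane takes the place of the complete bipartite links, and a lower bound which needs no large girth takes the place of the determinant estimate of \cite{OAI}.

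\subsection{Buildings of type $\tilde A_2$}

Throughout, $q=p^e$ with $p$ prime, and
\[
F=\F_q,\qquad K=\F_{q^3},\qquad G=K^\times/F^\times,\qquad n=|G|=q^2+q+1,\qquad \kappa=\frac{2p}{p+1}.
\]
Note that $4/3\le\kappa<2$. Fix a two-dimensional $F$-subspace $L\subset K$ containing $1$, and let $D\subset G$ be the image of $L\setminus\{0\}$. This is Singer's difference set: it has $q+1$ elements, and every element of $G\setminus\{1\}$ equals $z/z'$ for exactly one pair $z,z'\in D$.

Let $\Sigma$ be the group of the $q!$ permutations of $D$ which fix $1$, and write $\supp\pi$ for the set of points moved by $\pi\in\Sigma$. Take three copies $A,B,C$ of $G$, with isomorphisms $z\mapsto a(z),b(z),c(z)$. For $\pi,\tau\in\Sigma$ put
\begin{equation}\label{eq:pres}
\Gamma(\pi,\tau)=\bigl\langle A,B,C \,\big|\, a(z)\,b(\pi z)\,c(\tau z)=1\quad\forall z\in D\bigr\rangle .
\end{equation}
These are the lattices of \cite[Theorem~0.2]{Ess}. The triples $(z,\pi z,\tau z)$ are the rows of the \emph{difference matrix}.

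\begin{Theorem}\label{th:simple}
Suppose that $\kappa^e\ge 65$. Let $\pi\in\Sigma$ be the transposition of two elements $z_1,z_2$ such that $z_1/z_2$ generates $G$. Then for every $\tau\in\Sigma$ the lattice $\Gamma(\pi,\tau)$ is virtually simple and not sofic. The proportion of $\tau\in\Sigma$ for which it is simple is at least $1-5q^{-1/3}>0$.
\end{Theorem}

The hypothesis means $e\ge15,11,9,8$ for $p=2,3,5,7$, and $e\ge7$ for $p\ge11$. Suitable $z_1,z_2$ always exist: write a generator as $z_1/z_2$ with $z_1,z_2\in D$, and if one of them is $1$, divide $D$ by a third of its elements.

\begin{Example}
Let $\Delta\subset\Z/n$ be a Singer difference set for $q=2^{15}$, translated so that it contains $0$ and its two consecutive elements are non-zero. If $\pi$ exchanges these two elements, then
\[
\langle\sigma_1,\sigma_2,\sigma_3\,|\,\sigma_1^n=\sigma_2^n=\sigma_3^n=1,\ \sigma_1^{\delta}\sigma_2^{\pi(\delta)}\sigma_3^{\delta}=1\quad\forall\delta\in\Delta\rangle
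\]
is virtually simple and not sofic.
\end{Example}

The simple lattices of Theorem~\ref{th:simple} have torsion, so they are not virtually torsion-free. They have property (T) by \cite{Zuk}, and different values of $q$ give different quasi-isometry classes by \cite{KW}.

For comparison, $\Gamma(\id,\id)$ comes from the arithmetic construction in \cite{CMSZ} (see \cite[Section~5]{Wit}) and is residually finite. The next result shows that it is isolated. Let $m$ be the least integer with $\kappa^m\ge400$, so that $9\le m\le21$.

\begin{Theorem}\label{th:ball}
The lattice $\Gamma(\pi,\tau)$ is virtually simple and not sofic in each of the following cases.
\begin{enumerate}
\item[(a)] $0<|\supp\pi\cup\supp\tau|\le q/p^m$.
\item[(b)] $0<|\supp\pi|\le\kappa^{e/2}/9$, and $\tau$ is arbitrary.
\end{enumerate}
\end{Theorem}

These results do not prove the full conjecture. They do not cover the case where $q$ is prime, or a random pair $(\pi,\tau)$. Along suitable sequences of $q$, however, we do reach a proportion $q^{-O(1)}$ of all pairs, see Corollary~\ref{cor:many}.

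\subsection{Buildings of type $\tilde C_2$}

Let $q\ge4$ be even and let $S,S'$ be two copies of $F^3$. The line stabilisers of the slanted symplectic quadrangle are the $q+2$ subspaces
\begin{equation}\label{eq:oval}
F\cdot(\alpha,\beta,\sqrt{\alpha\beta})\quad\text{for }[\alpha:\beta]\in\mathbb P^1(F),\qquad\text{and}\qquad F\cdot(0,0,1).
\end{equation}
For $j\in\Z/(q+2)$ choose $F$-linear maps $\psi_j:F\to S$ and $\psi'_j:F\to S'$. We require the images in each of the two families to run through the subspaces \eqref{eq:oval}, in any order.

\begin{Theorem}\label{th:c2}
If $q\ge2^{14}$ is a power of two, then for all such choices Essert's lattice
\[
\Gamma=\bigl\langle S,S',c\,\big|\,c^{q+2}=1,\ c^j\psi_j(t)c^{-j}=\psi'_j(t)\quad\forall j\in\Z/(q+2),\ t\in F\bigr\rangle
\]
is not residually finite and is virtually simple.
\end{Theorem}

\subsection{Overview}

Section~\ref{sec:prelim} states the results we quote and recalls soficity. The lower bound for ranks is proved in section~\ref{sec:rank}, and the facts about the Singer plane in section~\ref{sec:singer}. Sections~\ref{sec:a2} and~\ref{sec:c2} apply them to the lattices of types $\tilde A_2$ and $\tilde C_2$.

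\section{Lattices and finite approximations}\label{sec:prelim}

\subsection{Lattices}

\begin{Theorem}[Essert, Theorems 0.1 and 0.2 in \cite{Ess}]\label{th:essert}
The group $\Gamma(\pi,\tau)$ is a uniform lattice in a building of type $\tilde A_2$ and order $q$. It acts regularly on the panels of each type. The groups $A,B,C$ embed as the stabilisers of the vertices of a chamber. In particular, $A\cap B=1$.
\end{Theorem}

\begin{Theorem}[\cite{BFL} for type $\tilde A_2$, Theorem A in \cite{LW}]\label{th:nst}
Let $\Gamma$ act faithfully, properly and cocompactly on a thick irreducible two-dimensional affine building. Then every non-trivial normal subgroup of $\Gamma$ has finite index.
\end{Theorem}

The theorem also applies to subgroups of finite index. So if $\Gamma$ is not residually finite, the intersection of its subgroups of finite index is simple and of finite index. If $\Gamma$ has no non-trivial finite quotient, it is simple. See \cite[Section~1]{LW}.

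\subsection{Sofic groups}

\begin{Definition}
A group $\Lambda$ is \emph{sofic} if for every finite $E\subset\Lambda$ and every $\delta>0$ there are a finite set $\Omega\neq\emptyset$ and permutations $\omega\mapsto\omega g$ of $\Omega$, one for each $g\in\Lambda$ and trivial for $g=1$, such that all but $\delta|\Omega|$ points $\omega$ satisfy $(\omega g)h=\omega(gh)$ for all $g,h\in E$, and $\omega g\ne\omega$ for all $g\in E\setminus\{1\}$.
\end{Definition}

Residually finite groups, and in particular finite groups, are sofic. A reader interested only in finite quotients may take $\Lambda$ finite, $\Omega=\Lambda$ and $\varepsilon=0$ in the next lemma.

\begin{Lemma}\label{la:sofic}
Let $A,B,C$ be subgroups of order $n$ of a sofic group, with $A\cap B=1$. For every $\varepsilon>0$ there is a finite set $\Omega\ne\emptyset$ with free right actions of $A$, $B$ and $C$ such that all but $\varepsilon|\Omega|$ points $\omega$ satisfy the following, for $a\in A$, $b\in B$, $c\in C$.
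\begin{enumerate}
\item[(i)] $((\omega a)b)c=\omega$ whenever $abc=1$.
\item[(ii)] $\omega a\ne\omega b$ whenever $(a,b)\neq(1,1)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Apply the definition with $E=ABC$, and replace $\Omega$ by $n$ disjoint copies of itself. Let $\Omega_A$ be the set of $\omega$ such that $(\omega a)a'=\omega(aa')$ for all $a,a'\in A$ and $\omega a\ne\omega$ for $a\ne1$. This set is invariant under $A$, and $A$ acts freely on it. Its complement has at most $\delta|\Omega|$ points, and their number is divisible by $n$. Redefine the action of $A$ on the complement to be any free action, and do the same for $B$ and $C$.

Conditions (i) and (ii) consist of a number of equations and inequalities which is bounded in terms of $n$. Each failed at $O(\delta|\Omega|)$ points before the change, and each permutation was changed at no more than $\delta|\Omega|$ points. So it suffices to take $\delta$ small.
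\end{proof}

\section{A lower bound for ranks}\label{sec:rank}

In this section, $k$ is any field and $A,B$ are any finite groups.

\begin{Definition}
A \emph{code} on $A$ is a subspace $U\subseteq k^A$ which is invariant under left translations. Its \emph{rate} is $\vartheta(U)=\dim U/|A|$. If $A$ acts freely from the right on a finite set $\Omega$, then $U^\Omega$ is the space of all $f:\Omega\to k$ such that $a\mapsto f(\omega a)$ lies in $U$ for every $\omega\in\Omega$.
\end{Definition}

It suffices to test one point $\omega$ in each orbit. Hence $U^\Omega=\bigoplus_xU_x$, where $x$ runs over the orbits and $U_x\cong U$ consists of the functions supported on $x$.

\begin{Definition}
Let $A$ and $B$ act freely on $\Omega$. A point $\omega$ is \emph{transverse} if the points of $\omega A$ lie in distinct $B$-orbits and the points of $\omega B$ lie in distinct $A$-orbits.
\end{Definition}

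The two actions need not commute. The proof of the following bound uses random orders, a standard device in extremal set theory.

\begin{Proposition}\label{prop:lower}
Let $A$ and $B$ act freely on a finite set $\Omega$ with $N$ transverse points. Let $U_0,U$ be codes on $A$, and let $a_1,\dots,a_r\in A$ be distinct. Assume that there are functions $h_1,\dots,h_r:A\to k$ with $h_i(a_l)=\delta_{il}$ and $h_iU_0\subseteq U$. Let $V_0,V$ and $b_1,\dots,b_r$ satisfy the same assumptions for $B$. Then for every non-zero matrix $(m_{ij})$ the form
\[
\beta(f,g)=\sum_{\omega\in\Omega}\ \sum_{i,j=1}^r m_{ij}\,f(\omega a_i)\,g(\omega b_j)
\]
on $U^\Omega\times V^\Omega$ has rank at least $N\,\vartheta(U_0)\,\vartheta(V_0)/r^2$.
\end{Proposition}

For $r=1$ we may take $h_1=1$, $U_0=U$ and $V_0=V$.

\begin{proof}
Choose linear orders on the set of $A$-orbits and on the set of $B$-orbits. Call a pair $(x,y)$ of an $A$-orbit and a $B$-orbit \emph{good} if there are $f\in U_x$ and $g\in V_y$ with
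\[
\beta(f,g)\ne0,\qquad \beta(f,V_{y'})=0\ \text{ for all }y'<y,\qquad \beta(U_{x'},g)=0\ \text{ for all }x'<x.
\]
If $f$ belongs to the good pair $(x,y)$ and $g'$ to the good pair $(x',y')$, then $\beta(f,g')\ne0$ implies $y\le y'$ and $x\ge x'$. This relation is a partial order on pairs. So the matrix of these values is triangular with non-zero diagonal, and $\rk\beta$ is at least the number of good pairs.

Fix $i,j$ with $m_{ij}\ne0$. Let $\omega$ be transverse, $x=\omega A$ and $y=\omega B$. Order $A$ by declaring $a<a'$ if $\omega aB<\omega a'B$. For $a\in A$ and $1\le l\le r$ consider the condition
\[
\mathcal F_l(a):\quad\begin{array}{l}\text{there is $f\in U_0$ with $f(aa_l)\ne0$ which vanishes}\\ \text{at $a'a_1,\dots,a'a_r$ for all $a'<a$.}\end{array}
\]
Define $\mathcal F'_l(b)$ for $b\in B$ in the same way, using the order of the $A$-orbits.

We claim that $(x,y)$ is good if $\mathcal F_i(1)$ and $\mathcal F'_j(1)$ hold. Take $f$ as in $\mathcal F_i(1)$, and transfer $h_if\in U$ to a function $\hat f\in U_x$ along $a\mapsto\omega a$. Define $\hat g\in V_y$ likewise. On $U_x\times V_{y'}$, only points of $x\cap y'$ contribute to the outer sum in $\beta$. Hence $\beta(\hat f,V_{y'})=0$ for $y'<y$, and symmetrically for $\hat g$. Since $x\cap y=\{\omega\}$, we also have $\beta(\hat f,\hat g)=m_{ij}f(a_i)g(b_j)\ne0$. This proves the claim. Distinct transverse points give distinct pairs.

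Now choose the two orders independently and uniformly at random. The induced orders on $A$ and $B$ are then independent and uniform. It remains to show that $\mathcal F_i(1)$ has probability at least $\vartheta(U_0)/r$, since the same argument applies to $\mathcal F'_j(1)$.

By left invariance, the probability $p_l$ of $\mathcal F_l(a)$ does not depend on $a$. List $A$ in increasing order as $a^{(1)},a^{(2)},\dots$, and let $W_t\subseteq U_0$ consist of the functions vanishing at $a^{(s)}a_l$ for all $s\le t$ and all $l$. Let $Z_t\subseteq A$ be the set of points at which some element of $W_{t-1}$ is non-zero. Then $\mathcal F_l(a^{(t)})$ says that $a^{(t)}a_l\in Z_t$. There are exactly $|Z_t|$ elements $a$ with $aa_l\in Z_t$, and none of them is among the first $t-1$. Given these first $t-1$ elements, $\mathcal F_l(a^{(t)})$ thus has probability $|Z_t|/(|A|-t+1)$, whatever $l$ is. Summing over $t$ shows that $p_1=\dots=p_r$.

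Finally, $W_0=U_0$ and $W_{|A|}=0$, and $\dim W_{t-1}-\dim W_t$ is at most the number of $l$ for which $\mathcal F_l(a^{(t)})$ holds. Summing over $t$ and taking expectations gives $\dim U_0\le r|A|p_i$.
\end{proof}

\section{Polynomials on the Singer plane}\label{sec:singer}

All functions in this section and the next take values in $K$. The map $u(z)=z^{q-1}$ is an injective homomorphism $G\to K^\times$. So $1,u,\dots,u^{n-1}$ are distinct characters of $G$, and they are linearly independent. Put $v=u^{q+1}$, that is, $v(z)=z^{q^2-1}$.

\begin{Definition}
For $d\geq0$, let $R_d$ be the span of the characters $u^iv^j$ with $i,j\ge0$ and $i+j\le d$.
\end{Definition}

Both $R_d$ and $uR_d$ are codes on $G$, and $R_dR_{d'}\subseteq R_{d+d'}$. For $d\le q-1$ the exponents $i+(q+1)j$ are distinct and smaller than $q^2$. Hence both codes have dimension $\binom{d+2}2$, and the trivial character does not occur in $uR_d$. Given $r$ distinct points of $G$, Lagrange interpolation in $u$ provides functions $h_1,\dots,h_r\in R_{r-1}$ as required in Proposition~\ref{prop:lower}.

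We will use the power sums
\begin{equation}\label{eq:power}
\sum_{t\in F}t^i=0\quad(0\le i<q-1),\qquad\sum_{t\in F}t^{q-1}=-1.
\end{equation}

\begin{Lemma}\label{la:zero}
Every $f\in uR_{q-1}$ satisfies $\sum_{z\in D}f(z)=0$.
\end{Lemma}

\begin{proof}
On $K^\times$ we have $u\cdot u^iv^j=z^{q-1-i-j}(z^q)^i(z^{q^2})^j$, and $z,z^q,z^{q^2}$ are $F$-linear in $z$. In coordinates on $L\cong F^2$, the function $f$ is therefore a homogeneous polynomial of degree $q-1$. Each of its monomials has an exponent smaller than $q-1$, so its sum over $L$ vanishes by \eqref{eq:power}. This sum equals $(q-1)\sum_{z\in D}f(z)$.
\end{proof}

For a polynomial $P\in K[T]$, let $\varphi_P:G\to K$ be equal to $P(u)$ on $D$ and to zero elsewhere. Let $\rho(P)$ be the rank of the matrix $(\varphi_P(x/y))_{x,y\in G}$. Part (i) of the next lemma is the upper bound in the classical formula for the $p$-rank of the plane \cite{MM}. Part (ii) is a variant of the kind used for lifted codes \cite{GKS}.

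\begin{Lemma}\label{la:prank}
\begin{enumerate}
\item[(i)] $\rho(1)\le\kappa^{-e}q^2+1$.
\item[(ii)] If $1\le l\le e$ and $\deg P<q/p^l$, then $\rho(P)\le\frac32\kappa^{-l}q^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For a character $\chi$, the matrix $(\chi(x/y))$ has rank one. So we only have to count the characters needed to express $\varphi_P$. Write $L=\{z:\Tr(\mu z)=0\}$ with $\mu\in K^\times$, where $\Tr$ is the trace from $K$ to $F$. The indicator function of $D$ is
\[
1-\Tr(\mu z)^{q-1}=1-u\prod_{t=0}^{e-1}\bigl(\mu^{p^t}+(\mu^qu)^{p^t}+(\mu^{q^2}v)^{p^t}\bigr)^{p-1}.
\]
A monomial $u^iv^j$ can occur in the product only if the digits of $i$ and $j$ in base $p$ satisfy $i_t+j_t\le p-1$ for all $t$. There are $\binom{p+1}2=p^2/\kappa$ possibilities for each pair of digits. This proves (i).

For (ii) put $h=q/p^l$. In such a monomial, write $i=i'h+i''$ and $j=j'h+j''$ with $0\le i'',j''<h$. There are $(p^2/\kappa)^l$ possibilities for $(i',j')$, and $i''+j''\le h-1$. Multiplication by $P(u)$ adds a number between $0$ and $h-1$ to $i''$. This leaves at most $h(h+1)/2+h(h-1)$ possibilities for the resulting pair $(i'',j'')$. The term $P(u)\cdot1$ contributes at most $h$ further characters. Since $p^2/\kappa\ge3$, we get
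\[
\rho(P)\le(p^2/\kappa)^l\bigl(\tfrac32h^2-\tfrac12h\bigr)+h\le\tfrac32\kappa^{-l}q^2.\qedhere
\]
\end{proof}

\section{Lattices in buildings of type $\tilde A_2$}\label{sec:a2}

\subsection{The obstruction}

\begin{Proposition}\label{prop:main}
Let $(\pi,\tau)$ be as in Theorem~\ref{th:simple} or in Theorem~\ref{th:ball}. Then no sofic group contains copies $A,B,C$ of $G$ which satisfy the relations \eqref{eq:pres} and $A\cap B=1$.
\end{Proposition}

\begin{proof}
Suppose otherwise, and take $\Omega$ as in Lemma~\ref{la:sofic}. A point which is not transverse lies in the $A$-orbit or the $B$-orbit of a point violating (ii). So there are $N\ge(1-2n\varepsilon)|\Omega|$ transverse points.

For $f,g:\Omega\to K$ and $\omega\in\Omega$ define functions on $G$ by
\[
f_\omega(z)=f(\omega a(z)^{-1}),\qquad g_\omega(z)=g(\omega b(z)).
\]
Accordingly, we identify $G$ with $A$ by $z\mapsto a(z)^{-1}$ and with $B$ by $z\mapsto b(z)$. In each case below we choose a polynomial $P$ and integers $d,d'$ with $d+d'+\deg P\le q-1$. We regard $U=R_d$ as a code on $A$ and $V=uR_{d'}$ as a code on $B$. By Lemma~\ref{la:zero},
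\begin{equation}\label{eq:orth}
\sum_{z\in D}\varphi_P(z)f(z)g(z)=0\qquad\text{for }f\in U,\ g\in V.
\end{equation}
Define bilinear forms on $U\times V$ and on $U^\Omega\times V^\Omega$ by
\[
\lambda(f,g)=\sum_{z\in D}\varphi_P(\tau z)f(z)g(\pi z),\qquad\beta(f,g)=\sum_{\omega\in\Omega}\lambda(f_\omega,g_\omega).
\]

\medskip\noindent\emph{The upper bound.} For each $z$, substitute $\omega a(z)$ for $\omega$. This gives
\[
\beta(f,g)=\sum_{\omega\in\Omega}\sum_{z\in D}\varphi_P(\tau z)\,f(\omega)\,g\bigl((\omega a(z))b(\pi z)\bigr).
\]
If $\omega$ satisfies (i), then $(\omega a(z))b(\pi z)=\omega c(\tau z)^{-1}$ for all $z\in D$. So outside at most $\varepsilon|\Omega|$ rows, the $\Omega\times\Omega$ matrix of this expression agrees with the matrix having the entry $\varphi_P(y)$ in position $(\omega,\omega c(y)^{-1})$, for $y\in G$, and zeros elsewhere. The latter matrix is block diagonal, with one block $(\varphi_P(x/y))_{x,y}$ for each $C$-orbit. Therefore
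\begin{equation}\label{eq:upper}
\rk\beta\le\bigl(\rho(P)/n+\varepsilon\bigr)|\Omega|.
\end{equation}
In each case we will find a number $\ell>\rho(P)$, independent of $\varepsilon$, with $\rk\beta\ge N\ell/n$. For small $\varepsilon$ this contradicts \eqref{eq:upper}.

\medskip\noindent\emph{The case of Theorem~\ref{th:simple}.} Here $q\ge2^{15}$. Take $P=1$, $d=\lceil(q-1)/2\rceil$ and $d'=\lfloor(q-1)/2\rfloor$. Subtracting \eqref{eq:orth} from $\lambda$ gives
\[
\lambda(f,g)=-\bigl(f(z_1)-f(z_2)\bigr)\bigl(g(z_1)-g(z_2)\bigr).
\]
The operator $\partial f(x)=f(xz_1)-f(xz_2)$ multiplies a character $\chi$ by $\chi(z_1)-\chi(z_2)$. As $z_1/z_2$ generates $G$, this factor vanishes only for the trivial character. So $\partial U$ and $\partial V$ are codes of dimensions $\binom{d+2}2-1$ and $\binom{d'+2}2$. Both numbers are at least $q^2/8$.

Put $\tilde f(\omega)=f_\omega(z_1)-f_\omega(z_2)$, and define $\tilde g$ in the same way. Then $\tilde f_\omega=\partial f_\omega$, so $f\mapsto\tilde f$ maps $U^\Omega$ onto $(\partial U)^\Omega$. Likewise $g\mapsto\tilde g$ maps $V^\Omega$ onto $(\partial V)^\Omega$. Since $\beta(f,g)=-\sum_\omega\tilde f(\omega)\tilde g(\omega)$, Proposition~\ref{prop:lower} with $r=1$ allows us to take
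\[
\ell=\frac{q^4}{64n}>\frac{q^2-q}{64}>\frac{q^2}{65}+1\ge\rho(1).
\]
The last step is Lemma~\ref{la:prank}(i).

\medskip\noindent\emph{The case of Theorem~\ref{th:ball}(a).} Put $E=\supp\pi\cup\supp\tau$ and $h=q/p^m$. Then $2\le|E|\le h\le q/512$, and so $q\ge1024$. Pick $z_0\in E$ and put $y_0=\tau z_0\in E$. Take
\[
P(T)=\prod_{y\in E\setminus\{y_0\}}(T-u(y)),\qquad d=d'=\lfloor(q-h)/2\rfloor.
\]
We have $\deg P\le h-1$. The terms of $\lambda$ and of \eqref{eq:orth} agree for $z\notin E$. Since $\tau$ preserves $E$, each of the two sums has only one term with $z\in E$ whose coefficient is non-zero. Hence
\[
\lambda(f,g)=\varphi_P(y_0)\bigl(f(z_0)g(\pi z_0)-f(y_0)g(y_0)\bigr),\qquad\varphi_P(y_0)\ne0.
\]
The pairs $(z_0,\pi z_0)$ and $(y_0,y_0)$ are different, because $z_0\in E$. So $\beta$ has the shape required in Proposition~\ref{prop:lower} with $r=2$, after adding a point with zero coefficients if necessary. We use $U_0=R_{d-1}$ and $V_0=uR_{d-1}$. Their dimension is
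\[
\frac{d(d+1)}2\ge\frac{(q-h)^2-1}8\ge0.996\,\frac{q^2}8 .
\]
As $n\le1.001q^2$, we may take
\[
\ell=\frac{(0.996\,q^2/8)^2}{4n}>0.0038\,q^2>\frac32\cdot\frac{q^2}{400}\ge\rho(P),
\]
where the last step is Lemma~\ref{la:prank}(ii) with $l=m$.

\medskip\noindent\emph{The case of Theorem~\ref{th:ball}(b).} Put $r=|\supp\pi|\ge2$. Then $324\le81r^2\le\kappa^e<q$, and so $r<q/162$. Take $P=1$ and $d=d'=\lfloor(q-1)/2\rfloor$. By \eqref{eq:orth},
\[
\lambda(f,g)=\sum_{z\in\supp\pi}f(z)\bigl(g(\pi z)-g(z)\bigr),
\]
which is given by a non-zero $r\times r$ matrix. We apply Proposition~\ref{prop:lower} with $U_0=R_{d-r+1}$ and $V_0=uR_{d-r+1}$. Their dimension is at least $(q/2-r)^2/2\ge0.12\,q^2$, so we may take $\ell=0.0144\,q^4/(r^2n)$. By Lemma~\ref{la:prank}(i),
\[
r^2n\,\rho(1)\le\frac{(q^2+\kappa^e)\,n}{81}\le\frac{q^4}{80}<0.0144\,q^4.
\]
Thus $\ell>\rho(1)$ in this case too.
\end{proof}

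By Theorem~\ref{th:essert} and Proposition~\ref{prop:main}, the lattices in question are not sofic, and hence not residually finite. By Theorem~\ref{th:nst} they are virtually simple. This proves Theorem~\ref{th:ball} and the first assertion of Theorem~\ref{th:simple}.

\begin{Corollary}\label{cor:many}
Let $q_0$ satisfy the hypothesis of Theorem~\ref{th:simple}, and let $q=q_0^t$ with $3\nmid t$. For a suitable choice of $L$, the lattice $\Gamma(\pi,\tau)$ is virtually simple and not sofic for a proportion at least $q^{-2q_0}$ of all pairs $(\pi,\tau)\in\Sigma^2$.
\end{Corollary}

\begin{proof}
We mark the objects belonging to $q_0$ with an index $0$. Since $3\nmid t$, we have $K=K_0\otimes_{F_0}F$. So $G_0$ embeds in $G$, and $D_0\subseteq D$ if $L$ is the $F$-span of $L_0$. Fix $(\pi_0,\tau_0)$ as in Theorem~\ref{th:simple}. If $(\pi,\tau)$ extends this pair, then $\Gamma(\pi,\tau)$ contains subgroups $A_0,B_0,C_0$ as in Proposition~\ref{prop:main}. There are $((q-q_0)!)^2\ge q^{-2q_0}(q!)^2$ such extensions.
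\end{proof}

\subsection{Simple lattices}

We now prove the second assertion of Theorem~\ref{th:simple}. By Theorem~\ref{th:nst}, it suffices to bound the proportion of $\tau$ for which $\Gamma(\pi,\tau)$ has a finite simple quotient. Recall that $q\ge2^{15}$.

For a subgroup $H\le G$, call $z,z'\in D$ \emph{$H$-equivalent} if $z/z'\in H$. Exactly $|H|-1$ ordered pairs of distinct elements are $H$-equivalent. If $H\ne G$, then $|H|\le n/3$, because $n$ is odd. A class of size $t$ then satisfies $t(t-1)<n/3$, so $t\le2q/3$.

\begin{Lemma}\label{la:nonab}
The proportion of $\tau\in\Sigma$ for which $\Gamma(\pi,\tau)$ has a non-abelian finite simple quotient is at most $4n^{1/3}/q$.
\end{Lemma}

\begin{proof}
Let $Q$ be such a quotient. Since $D$ generates $G$, any two of the images of $A,B,C$ generate $Q$. These images are abelian, so any two of them intersect in a central, hence trivial, subgroup.

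Let $H_A,H_B,H_C\le G$ be the kernels of the maps to $Q$ given by $a,b,c$. If $z,z'\in D$ and $z/z'\in H_A$, then the relations give $b(\pi z/\pi z')=c(\tau z'/\tau z)$ in $Q$, and both sides must be trivial. The same argument applies after cyclically permuting the relations. So the three conditions
\[
z/z'\in H_A,\qquad\pi z/\pi z'\in H_B,\qquad\tau z/\tau z'\in H_C
\]
are equivalent. By counting pairs, the three kernels have the same order. As $G$ is cyclic, they are one subgroup $H$, and $\tau$ preserves $H$-equivalence. We have $H\ne G$ because $Q\ne1$, and $H\ne1$ by Proposition~\ref{prop:main} applied to $Q$.

Fix $H$ with $1\ne H\ne G$. Take distinct $H$-equivalent points $z,z'$ with $z'\ne1$, and two points of $D\setminus\{1\}$ outside their class. A $3$-cycle on $z'$ and these two points does not preserve $H$-equivalence. So the stabiliser of this relation in the symmetric group $\Sigma$ of degree $q$ does not contain the alternating group, and its index is at least $q$. The number of subgroups $H$ is at most the number of divisors of $n$, which is at most $4n^{1/3}$.
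\end{proof}

\begin{Lemma}\label{la:ab}
The proportion of $\tau\in\Sigma$ for which $\Gamma(\pi,\tau)$ is not perfect is at most $n^2\,2^{-q/3}$.
\end{Lemma}

\begin{proof}
Suppose that $\Gamma(\pi,\tau)$ maps onto $\Z/l$ for a prime $l$, which must divide $n$. Fix an epimorphism $\eta:G\to\Z/l$. Then there is a non-zero triple $(x,y,w)\in(\Z/l)^3$ with
\[
x\,\eta(z)+y\,\eta(\pi z)+w\,\eta(\tau z)=0\qquad\forall z\in D.
\]
The fibres of $\eta$ on $D$ have at most $2q/3$ elements, so $\eta(z)\ne0$ for some $z\in D\setminus\{z_1,z_2\}$. If $w=0$, this $z$ gives $y=-x$. Then $z=z_1$ gives $x\,\eta(z_1/z_2)=0$, and hence $x=y=0$, a contradiction.

So $w\ne0$, and $\eta\circ\tau$ is one of at most $l^2$ functions on $D$. For each of them, the possible $\tau$ form at most one coset of the subgroup of $\Sigma$ preserving every fibre of $\eta$. Some union of fibres meets $D\setminus\{1\}$ in $t$ points with $q/3\le t\le2q/3$. So this subgroup has index at least $\binom qt\ge2^{q/3}$. Finally, the sum of $l^2$ over the primes $l$ dividing $n$ is at most $n^2$.
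\end{proof}

For $q\ge2^{15}$ the two bounds add up to less than $5q^{-1/3}\le5/32$. This completes the proof of Theorem~\ref{th:simple}.

\begin{Remark}
The proportion $\kappa^{-e}$ in Lemma~\ref{la:prank}(i) has to be smaller than a product of two rates, each close to $1/8$. For $e=1$ it exceeds $1/2$, which is why prime orders are not covered. The identity \eqref{eq:orth} is useful only if two columns of the difference matrix agree in many rows, which is why random pairs are not covered.
\end{Remark}

\section{Lattices in buildings of type $\tilde C_2$}\label{sec:c2}

\paragraph{Situation} Let $q$ be even. We first derive the coordinates \eqref{eq:oval}. The Singer group in \cite[Theorem~3.10]{Ess} consists of unipotent matrices determined by their first rows $(1,\alpha,\beta,\gamma)$. They multiply by the rule
\[
(\alpha,\beta,\gamma)(\alpha',\beta',\gamma')=(\alpha+\alpha',\ \beta+\beta',\ \gamma+\gamma'+\alpha\beta'+\alpha'\beta).
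\]
The line stabilisers are the groups $\{(t\alpha,t\beta,0):t\in F\}$ and $\{(0,0,t):t\in F\}$. They are copies of $(F,+)$, which is written $\Z/q$ in \cite{Ess}. The map $(\alpha,\beta,\gamma)\mapsto(\alpha,\beta,\sqrt{\gamma+\alpha\beta})$ is an isomorphism onto $F^3$ which takes them to the subspaces \eqref{eq:oval}.

\begin{Theorem}[Essert, Theorem 6.3 in \cite{Ess}]\label{th:essertc2}
The group $\Gamma$ of Theorem~\ref{th:c2} is a uniform lattice in a building of type $\tilde C_2$. The groups $S$, $S'$ and $\langle c\rangle\cong\Z/(q+2)$ embed as vertex stabilisers. The vertices fixed by $c^jSc^{-j}$ and by $S'$ span a panel with stabiliser $\psi'_j(F)$.
\end{Theorem}

In this type the third link is complete bipartite, as in \cite{OAI}. The remainder comes from the last subspace in \eqref{eq:oval}, which is the only one on which the quadratic form $\Theta(x,y,z)=z^2+xy$ does not vanish.

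\begin{proof}[Proof of Theorem~\ref{th:c2}]
After conjugating $S$ by a power of $c$, shifting the index $j$ and rescaling $t$, we may assume that $\psi_0(t)=(0,0,t)$. Choose new linear coordinates on $S'$ such that $\psi_0'(t)=(0,0,t)$ as well. In $\Gamma$ we have $\psi_0=\psi_0'$, and $Z=\psi_0(F)$ equals $S\cap S'$ by Theorem~\ref{th:essertc2}.

Suppose that $\Gamma$ is residually finite. Then it has a finite quotient $Q$ in which $S$, $S'$ and $\langle c\rangle$ embed and in which $S\cap S'=Z$.

All functions now take values in $F$. Put $d=q/2-1$. Let $U$ consist of the functions on $S$ which are polynomials of degree at most $d$ in the four quantities $x,y,z,\Theta$. Let $V$ consist of the polynomials of degree at most $d$ on $S'$. Both are codes, since a translate of $\Theta$ differs from $\Theta$ by an affine function. On $U^Q\times V^Q$ consider
\[
\beta(f,g)=\sum_{\omega\in Q}\ \sum_{j\in\Z/(q+2)}f(\omega c^j)\,g(\omega).
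\]
Each coset of $\langle c\rangle$ contributes the product of the sums of $f$ and $g$ over it. Hence
\begin{equation}\label{eq:c2upper}
\rk\beta\le\frac{|Q|}{q+2}.
\end{equation}

For fixed $j$, the coset $\omega\psi'_j(F)$ contributes
\[
\sum_{t\in F}f\bigl(\omega c^j\psi_j(t)\bigr)\,g\bigl(\omega\psi'_j(t)\bigr),
\]
by the relations of $\Gamma$. If $j\ne0$, then $\Theta$ is affine on every coset of $\psi_j(F)$. The summand is then a polynomial in $t$ of degree at most $2d=q-2$, and the sum vanishes by \eqref{eq:power}. Therefore $\beta(f,g)=\sum_{\omega\in Q}f(\omega)g(\omega)$.

For $1\le i\le d$, let $U_i\subseteq U$ consist of the functions of degree at most $q-1-i$ in $z$, and let $V_i\subseteq V$ consist of those of degree at most $i$ in $z$. These are codes. Summing over cosets of $Z$ shows that $\beta$ vanishes on $U_i^Q\times V_{i'}^Q$ for $i'<i$. By block triangularity, $\rk\beta\ge\sum_ir_i$, where $r_i$ is the rank of $\beta$ on $U_i^Q\times V_i^Q$.

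Taking the coefficient of $z^{q-1-i}$ maps $U_i$ onto a code $\bar U_i$ on $S/Z$. Taking the coefficient of $z^i$ maps $V_i$ onto a code $\bar V_i$ on $S'/Z$. The groups $S/Z$ and $S'/Z$ act freely on $\Omega=Q/Z$, and every point is transverse because $S\cap S'=Z$. By \eqref{eq:power}, $r_i$ is the rank of the form $\sum_{\omega\in\Omega}\bar f(\omega)\bar g(\omega)$ on $\bar U_i^\Omega\times\bar V_i^\Omega$. Proposition~\ref{prop:lower} with $r=1$ gives
\[
r_i\ge\frac{|Q|}q\cdot\frac{\dim\bar U_i}{q^2}\cdot\frac{\dim\bar V_i}{q^2}.
\]

The code $\bar V_i$ contains all polynomials in $x,y$ of degree at most $d-i$. To treat $\bar U_i$, write $q-1-i=2s+\epsilon$ with $\epsilon\in\{0,1\}$. Multiplying by $z^\epsilon\Theta^s$ shows that $\bar U_i$ contains all polynomials in $x,y$ of degree at most $d-s-\epsilon=\lfloor(i-1)/2\rfloor$. Thus $\dim\bar U_i\ge i^2/8$ and $\dim\bar V_i\ge(q/2-i)^2/2$. Using $\sum_{i=1}^{M-1}i^2(M-i)^2=(M^5-M)/30$ with $M=q/2$, we obtain
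\[
\rk\beta\ge\frac{|Q|}{16q^5}\cdot\frac{(q/2)^5-q/2}{30}=\frac{1-16q^{-4}}{15360}\,|Q|.
\]
For $q\ge2^{14}=16384$ this contradicts \eqref{eq:c2upper}. So $\Gamma$ is not residually finite, and it is virtually simple by Theorem~\ref{th:nst}.
\end{proof}

\end{document}
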